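# Berger's holonomy theorem for connections with closed skew-symmetric torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible restricted holonomy groups of metric connections whose torsion is a closed 3-form. The torsion is not assumed parallel. On compact manifolds these groups are exactly the irreducible Riemannian holonomy groups. On complete manifolds exactly one more family occurs, Sp(m)U(1) for m ≥ 2. Without completeness, every connected Lie subgroup of SO(n) occurs.

## 1. Introduction

A *closed torsion geometry* is a connected Riemannian manifold $(M^n,g)$, $n\ge2$, with a closed 3-form $T$. It carries the metric connection $\nabla=\nabla^g+\frac12T$, whose torsion is $T$. Such connections occur in generalized Riemannian geometry, in pluriclosed Hermitian geometry and in sigma models. Throughout, *holonomy* means the restricted holonomy group $H\subset\mathrm{SO}(n)$ of $\nabla$, and *irreducible* means irreducible over $\mathbb R$.

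### Previous results

For $T=0$, the theorem of Berger and Simons [Be, Si] says that an irreducible holonomy group is one of
$$\mathrm{SO}(n),\ \mathrm U(m),\ \mathrm{SU}(m),\ \mathrm{Sp}(m),\ \mathrm{Sp}(m)\mathrm{Sp}(1),\ G_2,\ \mathrm{Spin}(7),$$
or the connected isotropy group of an irreducible symmetric space. We call these groups *Riemannian*. All occur on compact manifolds [J]. With arbitrary torsion there is no restriction [HO].

The lack of a classification for skew torsion was noted by Horowitz–Tseytlin [HT, footnote 26] and by Agricola–Friedrich [AF]. The strongest results I know are these.

- For *parallel* torsion, the irreducible case was classified by Cleyton–Swann [CS] and completed by Moroianu–Schwahn [MS1]. Ni [Ni] treats Hermitian connections with parallel torsion, and [MS2] treats torsion that is both parallel and closed.
- Nagy [N2], Olmos–Reggiani [OR] and Reggiani [R] prove Berger-type theorems for groups containing the endomorphisms $T(X,\cdot)$ in their Lie algebras. The holonomy group need not be such a group.
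- For closed, non-parallel torsion, Stecker [St] proves a submersion theorem for reducible holonomy. There are also rigidity results when $H$ is assumed to lie in $\mathrm{SU}(m)$, $\mathrm{Sp}(m)$, $G_2$ or $\mathrm{Spin}(7)$; see [IS, IP, P].

### New results

**Theorem A.** *Let $H\subset \mathrm{SO}(n)$ be a connected irreducible Lie subgroup.*

1. *$H$ is the holonomy of a complete closed torsion geometry if and only if $H$ is Riemannian or $H=\mathrm{Sp}(m)\mathrm U(1)\subset\mathrm{SO}(4m)$ with $m\ge2$.*
2. *$H$ is the holonomy of a compact closed torsion geometry if and only if $H$ is Riemannian.*

**Theorem B.** *Every connected Lie subgroup $H\subset\mathrm{SO}(n)$ is the holonomy of a closed torsion geometry on an $n$-ball. If $H\subset \mathrm U(n/2)$, the connection can be taken to be the Bismut connection of a pluriclosed Hermitian metric.*

For example, an irreducible Bismut holonomy group of a compact pluriclosed manifold is always the holonomy group of a Kähler metric, although there is no local obstruction at all. Closedness of $T$ is needed in Theorem A: the canonical connection of the Berger space $\mathrm{SO}(5)/\mathrm{SO}(3)$ has skew torsion and irreducible holonomy $\mathrm{SO}(3)\subset\mathrm{SO}(7)$.

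### Method

The starting point is Nagy's theorem [N1, §3.1] that a totally skew Nijenhuis tensor is parallel when the characteristic torsion is closed. He projects the first Bianchi identity onto the part of $\Lambda^3$ that a $\mathfrak u(m)$-valued curvature cannot reach.

We do the same for an arbitrary holonomy algebra $\mathfrak h$, and also keep the complementary projection. For groups outside the list, it gives a Killing-type equation for an $\mathfrak h$-valued 1-form (§2). This equation makes the holonomy bundle locally homogeneous under a quadratic Lie algebra (§3). We classify these algebras (§4) and show that none gives a complete metric (§5). Sections 6 and 7 treat $\mathrm{Sp}(m)\mathrm U(1)$, and §8 proves Theorem B.

Several ideas come from physics. Section 3 is inspired by the chiral current algebras of [HP] and the dressing cosets of [KS, DHPT]. Section 7 uses the TsT transformation [LM], and §8 uses the non-abelian T-dual [dlOQ] of flat space. No result from these papers is assumed.

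## 2. The Bianchi identity

Put $V=\mathbb R^n$ and $R(X,Y,Z,W)=\langle([\nabla_X,\nabla_Y]-\nabla_{[X,Y]})Z,W\rangle$. Write $\mathfrak S$ for a cyclic sum. From $\nabla=\nabla^g+\frac12T$ we get
$$\begin{aligned}R(X,Y,Z,W)={}&R^g(X,Y,Z,W)+\tfrac12(\nabla^g_XT)(Y,Z,W)-\tfrac12(\nabla^g_YT)(X,Z,W)\\&+\tfrac14\langle T(X,Z),T(Y,W)\rangle-\tfrac14\langle T(Y,Z),T(X,W)\rangle,\end{aligned}\tag{1}$$
$$(\nabla_XT)(Y,Z,W)=(\nabla^g_XT)(Y,Z,W)-\tfrac12\mathfrak S_{Y,Z,W}\langle T(X,Y),T(Z,W)\rangle.\tag{2}$$
The cyclic sum of (1) is the identity used in [N1]:
$$\mathfrak S_{Y,Z,W}R(X,Y,Z,W)=(\nabla_XT)(Y,Z,W)+\tfrac12dT(X,Y,Z,W).$$
For $\mathfrak h\subset\mathfrak{so}(V)$ define
$$b:\operatorname{Hom}(V,\mathfrak h)\to\Lambda^3V,\qquad b(A)(u,v,w)=\mathfrak S_{u,v,w}\langle A_uv,w\rangle .$$
If $\mathfrak h$ is the holonomy algebra and $dT=0$, the identity reads
$$\nabla_XT=b\big(R(X,\cdot)\big).\tag{3}$$
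The map $b$ induces a parallel bundle map. Projecting (3) onto $\operatorname{im}b$ and its orthogonal complement gives the following.

**Lemma 1.** *Write $T=\tau+b(A)$ with $\tau\perp\operatorname{im}b$. Then $\nabla\tau=0$. If $b$ is injective, then $A$ is a well-defined smooth tensor and*
$$(\nabla_XA)_Y=R(X,Y).\tag{4}$$

For $\mathfrak h=\mathfrak u(m)$, the first assertion is Nagy's theorem.

The kernel of $b$ is the space of *weak curvature tensors* from Lorentzian holonomy theory. Leistner [L] proved that a subalgebra $\mathfrak h\subset\mathfrak{so}(n)$ spanned by the values of elements of $\ker b$ is a Riemannian holonomy algebra. By [G, proof of Theorem 1], the only other irreducible subalgebras with $\ker b\neq0$ are the $\mathfrak{sp}(m)\oplus\mathfrak u(1)$.

Call a connected irreducible group $H$ *exotic* if it is neither Riemannian nor $\mathrm{Sp}(m)\mathrm U(1)$. Thus **$b$ is injective for exotic $H$.** We also recall that a connected irreducible Lie subgroup of $\mathrm{SO}(n)$ is compact, with centre of dimension at most one.

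## 3. A Lie algebra acting on the holonomy bundle

In §§3–4, $M$ is simply connected and $H$ is exotic, of dimension $k$.

Let $P\to M$ be the holonomy bundle of $\nabla$. Any two points of $P$ are joined by a piecewise smooth horizontal curve. Let $\theta$ and $\omega$ be the solder and connection forms, and put $\theta^u=\langle\theta,u\rangle$. Let $B_u$ ($u\in V$) and $x^*$ ($x\in\mathfrak h$) be the standard horizontal and fundamental vector fields. We regard tensors on $M$ as equivariant functions on $P$. The structure equations give
$$[x^*,B_u]=B_{xu},\qquad [B_w,B_u]=-B_{T(w,u)}-R(w,u)^*,$$
$$i_{B_w}d\theta^u=T(w,\theta,u)+\langle\omega w,u\rangle,\qquad i_{x^*}d\theta^u=\theta^{xu}.\tag{5}$$

On $TP\oplus T^*P$ we use the projection $\rho$ to $TP$, the pairing $\langle X+\xi,Y+\eta\rangle=\frac12(\xi(Y)+\eta(X))$, and the Dorfman bracket twisted by the pull-back of $T$:
$$[X+\xi,Y+\eta]=[X,Y]+\mathcal L_X\eta-i_Yd\xi+T(X,Y,\cdot).$$
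Since $dT=0$, this is a Courant algebroid. That is, $\rho$ preserves brackets and
$$[a,[a',a'']]=[[a,a'],a'']+[a',[a,a'']],\qquad [a,fa']=f[a,a']+(\rho(a)f)a',$$
$$\rho(a)\langle a',a''\rangle=\langle[a,a'],a''\rangle+\langle a',[a,a'']\rangle,\qquad [a,a']+[a',a]=2d\langle a,a'\rangle.$$

Define sections
$$s_w=B_w-\theta^w,\qquad e_u=B_u+(A_u)^*+\theta^u .$$
The $s_w$ span a negative definite subbundle $S$ of rank $n$. Its orthogonal complement $S^\perp$ has signature $(n+k,k)$ and contains all $e_u$ and $x^*$. Put
$$\mathfrak d=\{a\in\Gamma(S^\perp):[a,\Gamma(S)]\subset\Gamma(S)\},\qquad \mathfrak l_p=\{a\in\mathfrak d:\rho(a)_p=0\}.$$

**Lemma 2.** *The sections $x^*$ and $e_u$ lie in $\mathfrak d$, and $[x^*,e_u]=e_{xu}$.*

*Proof.* Bracketing with $x^*$ is the Lie derivative, so equivariance gives $[x^*,s_w]=s_{xw}$ and $[x^*,e_u]=e_{xu}$. By (4), the vector part of $[s_w,e_u]$ is
$$-B_{T(w,u)}-R(w,u)^*+((\nabla_wA)_u)^*-B_{A_uw}=-B_{T(w,u)+A_uw}.$$
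The covector part is
$$i_{B_w}d\theta^u+i_{B_u}d\theta^w+i_{(A_u)^*}d\theta^w+\theta^{T(w,u)}.$$
By (5), the first two terms cancel and the third is $\theta^{A_uw}$. Hence $[e_u,s_w]=-[s_w,e_u]=s_{T(w,u)+A_uw}$. ∎

We identify $x$ with $x^*$ and $u$ with $e_u$. A *quadratic* Lie algebra is one with an invariant nondegenerate symmetric form. A subspace is *isotropic* if the form vanishes identically on it.

**Proposition 3.**

(a) *$\mathfrak d$ is a quadratic Lie algebra of signature $(n+k,k)$. The subalgebra $\mathfrak h$ is isotropic, $\mathfrak h^\perp=\mathfrak h\oplus V$, and $\mathfrak d=\mathfrak h+V+[V,V]$. The action $\operatorname{ad}|_{\mathfrak h}$ integrates to $H$.*

(b) *$\rho$ is a transitive action of $\mathfrak d$ on $P$. Each $\mathfrak l_p$ is an isotropic subalgebra of dimension $k$ with $\mathfrak l_p\cap\mathfrak h^\perp=0$. The horizontal space at $p$ is $\rho(\mathfrak l_p^\perp)_p$.*

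(c) *If $\mathfrak i$ is an isotropic ideal of $\mathfrak d$, then $\mathfrak l_p+\mathfrak i^\perp=\mathfrak d$.*

(d) *If $g$ is complete, every $\operatorname{Int}(\mathfrak d)$-conjugate of $\mathfrak l_p$ meets $\mathfrak h$ only in $0$.*

*Proof.* (a) Let $a,a'\in\mathfrak d$ and $s\in\Gamma(S)$. Since $[s,a]=-[a,s]\in\Gamma(S)$, we have $\rho(s)\langle a,a'\rangle=0$. So $\langle a,a'\rangle$ is constant along horizontal curves, and hence constant on $P$.

Also $\langle[a,a'],s\rangle=-\langle a',[a,s]\rangle=0$, and $[[a,a'],s]\in\Gamma(S)$ by the Jacobi identity. Thus $\mathfrak d$ is closed under the bracket. Constancy of the pairings makes the bracket skew and the form invariant.

We have $\langle e_u,e_v\rangle=\langle u,v\rangle$ and $\langle x^*,e_u\rangle=\langle x^*,y^*\rangle=0$. By dimension, the values of $\mathfrak h\oplus V$ at $p$ form the orthogonal complement in $S_p^\perp$ of the values of $\mathfrak h$. Moreover
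$$\langle x^*,[e_u,e_v]\rangle=\langle xu,v\rangle,\tag{6}$$
and these linear functions of $x$ span $\mathfrak h^*$. So $\mathfrak h+V+[V,V]$ evaluates onto $S^\perp_p$ at every $p$.

If $a\in\mathfrak d$ vanishes at one point, it is orthogonal to $\mathfrak d$ everywhere, so $a=0$. Thus evaluation $\mathfrak d\to S_p^\perp$ is an isometric isomorphism. Finally, $H$ acts on $\mathfrak d$ through its action on $P$.

(b) The map $\rho$ sends $\mathfrak h\oplus V$ isomorphically onto $T_pP$. Evaluation identifies $\mathfrak l_p$ with $S_p^\perp\cap T_p^*P$, which is the annihilator of the horizontal space. All the assertions follow.

(c) The space $\mathfrak l_p^\perp/\mathfrak l_p$ is positive definite. Hence $\mathfrak i\cap\mathfrak l_p^\perp\subset\mathfrak l_p$, or equivalently $\mathfrak l_p^\perp\subset\mathfrak i^\perp+\mathfrak l_p$. So the distribution $\rho(\mathfrak i^\perp)$ contains the horizontal distribution. It has constant rank and is involutive, because $\mathfrak i^\perp$ is an ideal in a transitive Lie algebra of vector fields. Since $P$ is horizontally connected, it is a single leaf. Thus $\rho(\mathfrak i^\perp)_p=T_pP$.

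(d) For $a\in\mathfrak h\oplus V$, integral curves of $\rho(a)$ project to curves of constant speed in $M$. Since $g$ is complete and $H$ is compact, $\rho(a)$ is complete. Its flow $f_t$ satisfies $\mathfrak l_{f_t(p)}=e^{-t\operatorname{ad}a}\mathfrak l_p$. By (a), these one-parameter groups generate $\operatorname{Int}(\mathfrak d)$. So every conjugate of $\mathfrak l_p$ is some $\mathfrak l_q$, and (b) applies. ∎

## 4. Local structure for exotic holonomy

**Theorem 4.** *One of the following holds.*

(i) *$\mathfrak d=\mathfrak h\ltimes(V\oplus\mathfrak h^*)$, where $V\oplus\mathfrak h^*$ is the two-step nilpotent algebra with $[u,v](x)=\langle xu,v\rangle$. The stabilizer $\mathfrak l_p$ is $\operatorname{Int}(\mathfrak d)$-conjugate to $\mathfrak h$.*

(ii) *There are a compact simple Lie algebra $\mathfrak g$ and embeddings $\iota,\varphi:\mathfrak h\to\mathfrak g$ under which its Killing form has the same pull-back. The pair $(\mathfrak g,\iota\mathfrak h)$ is non-symmetric, with irreducible isotropy module $V$. There is an isomorphism $\mathfrak d\cong\mathfrak g\oplus\mathfrak h$ taking $\mathfrak h$ to $\{(\iota x,x)\}$ and $\mathfrak l_p$ to $\{(\varphi x,x)\}$.*

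*Proof.* As an $H$-module, $\mathfrak d\cong V\oplus\mathfrak h\oplus\mathfrak h$. The module $V$ does not occur in $\mathfrak h$. Otherwise, by faithfulness, $\mathfrak h$ would be simple and $V$ its adjoint module, so $H$ would be Riemannian. Thus $V$ has multiplicity one in $\mathfrak d$, and every submodule either contains $V$ or lies in $V^\perp$.

Let $\mathfrak i$ be maximal among isotropic ideals of $\mathfrak d$. Then $\mathfrak i\subset V^\perp$, so $\mathfrak i\cap\mathfrak h^\perp=\mathfrak i\cap\mathfrak h$. This intersection is zero, because $[\mathfrak i\cap\mathfrak h,V]\subset\mathfrak i\cap V=0$. Hence $\mathfrak d=\mathfrak h+\mathfrak i^\perp$.

Write $\mathfrak h=\mathfrak h_0\oplus\mathfrak h_1$ as a sum of ideals, with $\mathfrak h_1=\mathfrak h\cap\mathfrak i^\perp$. As modules, $\mathfrak i\cong\mathfrak d/\mathfrak i^\perp\cong\mathfrak h_0$. So the quadratic Lie algebra $\mathfrak e=\mathfrak i^\perp/\mathfrak i$ satisfies
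$$\mathfrak e\cong V\oplus\mathfrak h_1\oplus\mathfrak h_1\quad\text{as an $H$-module.}\tag{7}$$
An $H$-invariant ideal of $\mathfrak e$ lifts to an ideal of $\mathfrak d$. By maximality, $\mathfrak e$ has no nonzero $H$-invariant isotropic ideal.

Consider the nilpotent characteristic ideal $\mathfrak n=[\mathfrak e,\operatorname{rad}\mathfrak e]$. We have $\mathfrak n\cap\mathfrak n^\perp=0$, so $\mathfrak e=\mathfrak n\oplus\mathfrak n^\perp$ as Lie algebras. Since $\mathfrak n\subset[\mathfrak e,\mathfrak e]$, this gives $\mathfrak n=[\mathfrak n,\mathfrak n]$, so $\mathfrak n=0$. Thus $\mathfrak e$ is reductive, and $V$ lies in its centre or in one simple ideal.

*Case 1: $V$ is central in $\mathfrak e$.* Then $\mathfrak h_1$ acts trivially on $V$, so $\mathfrak h_1=0$. Hence $\mathfrak i\cong\mathfrak h^*$, $\mathfrak i^\perp=V\oplus\mathfrak i$ and $[V,V]\subset\mathfrak i$. Invariance of the form gives $[\mathfrak i,\mathfrak i^\perp]=0$. Together with (6), this identifies $\mathfrak d$ as in (i).

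By Proposition 3(c), $\mathfrak l=\mathfrak l_p$ is a complement to the nilpotent ideal $\mathfrak i^\perp$. So $[\mathfrak l,\mathfrak l]$ and $[\mathfrak h,\mathfrak h]$ are both Levi subalgebras of $\mathfrak d$. They are nonzero, since $H\neq\mathrm{SO}(2)$. By Malcev's theorem we may conjugate $\mathfrak l$ so that they coincide.

If $\mathfrak h$ is semisimple, we now have $\mathfrak l=\mathfrak h$. Otherwise its centre is $\mathbb Rj$, and the centre of $\mathfrak l$ is spanned by some $j+v+\lambda$ with $v\in V$ and $\lambda\in\mathfrak h^*$. This element commutes with $[\mathfrak h,\mathfrak h]$, so $v=0$ and $\lambda$ vanishes on $[\mathfrak h,\mathfrak h]$. Isotropy gives $\lambda(j)=0$. Again $\mathfrak l=\mathfrak h$.

*Case 2: $V$ lies in a simple ideal $\mathfrak g$ of $\mathfrak e$.* The action of $H$ gives an equivariant injection $\iota:\mathfrak h\to\operatorname{Der}\mathfrak g=\mathfrak g$. By (7), $\mathfrak h_0$ embeds as a module in $\mathfrak h_1\oplus\mathfrak h_1$. But $\mathfrak h$ is multiplicity-free, as its centre has dimension at most one. So $\mathfrak h_0=0$ and $\mathfrak i=0$. Thus $\mathfrak d=\mathfrak g\oplus\mathfrak g'$ is an orthogonal sum of ideals, and $\iota$ is the projection of $\mathfrak h$ to $\mathfrak g$.

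Since $H$ is compact, $\iota\mathfrak h\subset\mathfrak k$ for some Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. The algebra $\mathfrak g$ is not complex, for then $\mathfrak p=i\mathfrak k$ and $V$ would have even multiplicity. So the form on $\mathfrak g$ is a nonzero multiple of the Killing form, and it is definite on $\iota\mathfrak h$.

As $\mathfrak h$ is isotropic, its projection to $\mathfrak g'$ is therefore injective. Since $\dim\mathfrak g\ge n+k$, this projection is an isomorphism and $\mathfrak g=\iota\mathfrak h\oplus V$.

The pair $(\mathfrak g,\iota\mathfrak h)$ is not symmetric, because $H$ is exotic. If $\mathfrak p\ne0$, irreducibility would force $\mathfrak k=\iota\mathfrak h$, making the pair symmetric. So $\mathfrak g$ is compact. The form is positive definite on $\mathfrak g\supset V$, and hence negative definite on $\mathfrak g'$. The $k$-dimensional isotropic subalgebra $\mathfrak l_p$ is then the graph of a homomorphism $\varphi:\mathfrak h\cong\mathfrak g'\to\mathfrak g$ with $|\varphi x|=|\iota x|$. ∎

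## 5. Exotic holonomy is never complete

**Proposition 5.** *Let $\iota,\varphi:\mathfrak h\to\mathfrak g$ be as in Theorem 4(ii). Then $\iota x$ and $\varphi x$ are $\operatorname{Int}(\mathfrak g)$-conjugate for some $x\ne0$.*

We use the Manturov–Wolf–Krämer classification of non-symmetric pairs with irreducible isotropy module [W]. It has 10 families and 33 isolated cases, tabulated in [LRT]. All of them appear below.

For a simple algebra, let $z$ be the coroot of the highest root $\delta$, and let $h^\vee$ be the dual Coxeter number. The Dynkin index $\operatorname{ind}U=\frac12\operatorname{tr}_Uz^2$ of a complex module is the sum of the squares of the positive eigenvalues of $z$.

**Lemma 6.** *If $\operatorname{ind}U<h^\vee+2$, all eigenvalues of $z$ on $U$ lie in $\{0,\pm1\}$.*

*Proof.* Otherwise $U$ has a highest weight $\lambda$ with $\lambda(z)\ge2$. The $2h^\vee-4$ roots with $\alpha(z)=1$ form pairs $\{\alpha,\delta-\alpha\}$. In each pair some root $\alpha$ has $(\lambda,\alpha)>0$. Then $\lambda-\alpha$ is a weight with $(\lambda-\alpha)(z)\ge1$. Hence $\operatorname{ind}U\ge4+(h^\vee-2)$. ∎

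*Proof of Proposition 5.*

**Step 1: $\mathfrak g$ exceptional.** In the following eleven pairs, $\mathfrak h$ has a simple factor of Dynkin index 1 in $\mathfrak g$.

| $\mathfrak g$ | $\mathfrak h$ |
|---|---|
| $G_2$ | $A_2$ |
| $F_4$ | $2A_2,\ A_1+G_2$ |
| $E_6$ | $3A_2,\ A_2+G_2$ |
| $E_7$ | $A_2+A_5,\ C_3+G_2,\ A_1+F_4$ |
| $E_8$ | $A_8,\ A_2+E_6,\ G_2+F_4$ |

The other four pairs are $(G_2,A_1)$, $(E_6,G_2)$, $(E_6,A_2)$ and $(E_7,A_2)$. Their indices are $28$, $3$, $9$ and $21$.

Restrict $\iota$ and $\varphi$ to the highest-root $\mathfrak{sl}_2$ of the factor in question. Both images have the stated index. By Dynkin's tables [D], in each case $\mathfrak g_{\mathbb C}$ has exactly one conjugacy class of $\mathfrak{sl}_2$-subalgebras of that index. For indices $1,28,3,9,21$, the corresponding nilpotent orbits are $A_1$, $G_2$, $3A_1$, $2A_2+A_1$, $A_4+A_1$. So $x=iz$ works, since elements of $\mathfrak g$ that are conjugate under the complex group are conjugate under the compact group.

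Now let $\mathfrak g$ be $\mathfrak{su}(N)$, $\mathfrak{sp}(N/2)$ or $\mathfrak{so}(N)$. Let $W$ and $W'$ be $\mathbb C^N$ with the actions $\iota$ and $\varphi$. They have the same index on every simple factor of $\mathfrak h$. It suffices to find $x\ne0$ with the same eigenvalues on $W$ and $W'$, including a zero eigenvalue if $\mathfrak g=\mathfrak{so}(N)$.

**Step 2: classical pairs of small index.** When $\mathfrak h$ is not simple, the last two columns below refer to the factor written first.

| type of $\mathfrak g$ | $\mathfrak h$ | $W$ or its dimension | $\operatorname{ind}W$ | $h^\vee$ |
|---|---|---|---|---|
| $\mathfrak{su}$ | $\mathfrak{su}(p)\oplus\mathfrak{su}(q),\ p\ge q$ | $\mathbb C^p\otimes\mathbb C^q$ | $q$ | $p$ |
| $\mathfrak{su}$ | $\mathfrak{su}(m),\ m\ge5$ | $\Lambda^2$ | $m-2$ | $m$ |
| $\mathfrak{su}$ | $\mathfrak{so}(10);\ E_6$ | $16;\ 27$ | $4;\ 6$ | $8;\ 12$ |
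| $\mathfrak{sp}$ | $\mathfrak{so}(m)\oplus\mathfrak{sp}(1),\ m\ge5$ | $\mathbb C^m\otimes\mathbb C^2$ | $4$ | $m-2$ |
| $\mathfrak{sp}$ | $\mathfrak{sp}(1)\oplus\mathfrak{so}(3)$ | $\mathbb C^2\otimes\mathbb C^3$ | $3$ | $2$ |
| $\mathfrak{sp}$ | $\mathfrak{sp}(3);\ \mathfrak{su}(6);\ \mathfrak{so}(12);\ E_7$ | $14;\ 20;\ 32;\ 56$ | $5;\ 6;\ 8;\ 12$ | $4;\ 6;\ 10;\ 18$ |
| $\mathfrak{so}$ | $\mathfrak{sp}(m)\oplus\mathfrak{sp}(1),\ m\ge2$ | $\mathbb C^{2m}\otimes\mathbb C^2$ | $2$ | $m+1$ |
| $\mathfrak{so}$ | $G_2;\ \mathfrak{so}(9);\ F_4$ | $7;\ 16;\ 26$ | $2;\ 4;\ 6$ | $4;\ 7;\ 9$ |

Lemma 6 applies to both $W$ and $W'$. On each, $z$ has the eigenvalues $1$ and $-1$ with multiplicity $\operatorname{ind}W$, and all other eigenvalues are zero. In the orthogonal cases $2\operatorname{ind}W<N$. So $x=iz$ works.

The same conclusion holds for the first factor of $\mathfrak{sp}(1)\oplus\mathfrak{so}(4)\subset\mathfrak{sp}(4)$, which has index 4. Indeed, an $\mathfrak{sl}_2$-module of index 4 with an eigenvalue $\ge2$ is $\mathbb C^3$ plus a trivial module, and this is not symplectic.

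**Step 3: the remaining classical pairs.** Here $\mathfrak h$ is simple, and $(\mathfrak h,W)$ is one of the following:

- $(\mathfrak{su}(2),S^3)$, or $(\mathfrak{su}(m),S^2)$ with $m\ge3$;
- with $\mathfrak g=\mathfrak{so}(N)$: an adjoint module of rank $\ge2$; $(\mathfrak{so}(m),S^2_0)$ with $m\ge5$; $(\mathfrak{sp}(m),\Lambda^2_0)$ with $m\ge3$; $(\mathfrak{sp}(4),42)$; $(\mathfrak{su}(8),70)$; $(\mathfrak{so}(16),128)$.

We claim that $W'\cong W\circ\sigma$ for a diagram automorphism $\sigma$, possibly trivial. For $\mathfrak{su}(2)$ this is clear, as $S^3$ is the only 4-dimensional module of index 10.

For the other algebras we use the standard lists of small irreducible modules, which follow from Weyl's dimension formula. Up to automorphisms, the lists below contain every nontrivial irreducible module of dimension at most $N$. Entries are written (dimension; index).

- $\mathfrak{su}(m)$: $(m;1)$, $(\frac{m(m-1)}2;m-2)$, $(\frac{m(m+1)}2;m+2)$, $(m^2-1;2m)$. For $m=6,7,8$ there is also $\Lambda^3$, respectively $(20;6),(35;10),(56;15)$. For $m=8$ there is also $(70;20)$. For $\mathfrak{su}(4)=\mathfrak{so}(6)$ there are also $(20;13),(20;16),(20;21)$.
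- $\mathfrak{so}(m)$, $m\ge7$: $(m;2)$, $(\frac{m(m-1)}2;2m-4)$, $(\frac{(m-1)(m+2)}2;2m+4)$. For $m\le14$ and $m=16$ there is also the spin or half-spin module $(d;d/4)$, with $d=2^{\lfloor(m-1)/2\rfloor}$.
- $\mathfrak{sp}(m)$, $m\ge2$: $(2m;1)$, $((m-1)(2m+1);2m-2)$, $(m(2m+1);2m+2)$. For $m=2,3,4$ there is also, respectively, $(14;14),(14;5),(42;14)$.
- $G_2$: $(7;2),(14;8)$. $F_4$: $(26;6),(52;18)$. $E_6$: $(27;6),(78;24)$. $E_7$: $(56;12),(133;36)$. $E_8$: $(248;60)$.

Dimension and index are additive. So some irreducible constituent $U$ of $W'$ satisfies
$$\dim U\le N,\qquad \frac{\operatorname{ind}U}{\dim U}\ge\frac{\operatorname{ind}W}{N}.$$
By the lists, either $U\cong W\circ\sigma$, or we are in one of four cases:

- $W$ is the adjoint module of $\mathfrak{su}(m)$, and $U$ is $S^2$ or its dual;
- $W$ is the adjoint module of $\mathfrak{su}(8)$, and $U=(56;15)$;
- $\mathfrak h=\mathfrak{su}(4)$, $W=(20;16)$ and $U=(20;21)$;
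- $\mathfrak h=\mathfrak{sp}(3)$, $W=(14;4)$ and $U=(14;5)$.

In each of these, $W'$ is orthogonal and $U$ is not. Then $W'$ would contain $U\oplus U^*$, which is impossible because $2\dim U>N$. This proves the claim.

Now take $x\neq0$ in the $\sigma$-fixed part $\mathfrak t^\sigma$ of a Cartan subalgebra. In the orthogonal cases we also need a zero eigenvalue. If $\dim\mathfrak t^\sigma\ge2$, choose $x$ in the kernel of a weight of $W$. Otherwise $\mathfrak h=\mathfrak{su}(3)$ and $W$ is adjoint, so zero is a weight. ∎

**Corollary 7.** *No complete closed torsion geometry has exotic holonomy.*

*Proof.* Pass to the universal cover and apply Theorem 4. In case (i), a conjugate of $\mathfrak l_p$ equals $\mathfrak h$. In case (ii), Proposition 5 gives a conjugate of $\mathfrak l_p$ containing a nonzero element $(\iota x,x)$ of $\mathfrak h$. Both contradict Proposition 3(d). ∎

## 6. Sp(m)U(1) does not occur on compact manifolds

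Suppose that $M$ is compact with holonomy $H=\mathrm{Sp}(m)\mathrm U(1)$, $m\ge2$. We show that $T=0$, which contradicts Berger's theorem. The proof adapts the soliton argument known for groups fixing a spinor [IS, IP, P]. We use orthonormal frames, sum over repeated indices, and put $|T|^2=T_{ijk}T_{ijk}$.

**A parallel 4-form.** Write $\mathfrak h=\mathfrak{sp}(m)\oplus\mathbb RJ^1$, where $J^1,J^2,J^3$ is the quaternionic triple. Put
$$\Phi^a_{ijkl}=J^a_{ij}J^a_{kl}+J^a_{ik}J^a_{lj}+J^a_{il}J^a_{jk}.$$
For a skew matrix $x$,
$$\tfrac12\Phi^a_{ijkl}x_{kl}=\tfrac12(J^a_{kl}x_{kl})J^a_{ij}+(J^axJ^a)_{ij}\qquad(\text{no sum over }a).$$
This operator is $-1$ on $\mathfrak{sp}(m)$. Its eigenvalue on $J^1$ is $2m-1$ for $a=1$, and $1$ for $a=2,3$. Hence
$$\Phi=\frac1{m-1}\Big(\Phi^1-\frac m2(\Phi^2+\Phi^3)\Big)\quad\text{satisfies}\quad\tfrac12\Phi_{ijkl}x_{kl}=x_{ij}\ \text{ for all }x\in\mathfrak h.\tag{8}$$
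The normalizer of $H$ in $\mathrm O(4m)$ preserves $\mathbb RJ^1$ and the plane spanned by $J^2,J^3$. So it fixes $\Phi$, which therefore defines a $\nabla$-parallel form on $M$.

**Two identities.** Define a vector field by $Y_i=-\frac16\Phi_{ijkl}T_{jkl}$. For any $A\in\operatorname{Hom}(V,\mathfrak h)$, write $A_{ijk}=\langle A_{e_i}e_j,e_k\rangle$. By (8), $-\frac16\Phi_{ijkl}b(A)_{jkl}=A_{jji}$. So (3) and (1) give
$$\nabla_jY_k=R_{jiik}=\mathrm{Ric}^g_{jk}-\tfrac14T_{jpq}T_{kpq}+\tfrac12\nabla^g_iT_{ijk}.\tag{9}$$

Since $-1\in H$, the parallel 3-form $\tau$ of Lemma 1 vanishes. Thus at each point $T=b(A)$ for some $A$, and $Y_i=A_{jji}$. Using (2), $dT=0$ and (8), we get
$$\operatorname{div}Y=\nabla_iY_i=\tfrac14\Phi_{ijkl}T_{ijp}T_{klp}=\tfrac16|T|^2+\tfrac12C,\qquad C:=\Phi_{ijkl}T_{ijp}A_{klp}.$$
Each $A_{e_k}$ annihilates $\Phi$. Evaluate this identity on $(e_i,e_j,e_k,e_p)$, multiply by $T_{ijp}$, and sum over all indices. The term where $A_{e_k}$ acts on $e_k$ gives $-6|Y|^2$, and each of the other three gives $-C$. So $C=-2|Y|^2$, and
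$$\operatorname{div}Y+|Y|^2=\tfrac16|T|^2.\tag{10}$$

**$Y$ is a gradient.** Let $\Delta=\operatorname{div}\operatorname{grad}$. There is a positive function $u$ with $\Delta u=\operatorname{div}(uY)$. It is the principal eigenfunction of the adjoint of $\Delta+Y$, an operator whose principal eigenvalue is zero. Write $u=e^{-f}$ and $Z=Y+\operatorname{grad}f$, so that $\operatorname{div}(e^{-f}Z)=0$.

By (9), $\nabla_jZ_k=s_{jk}+a_{jk}$, where
$$s_{jk}=\mathrm{Ric}^g_{jk}+\nabla^g_j\nabla^g_kf-\tfrac14T_{jpq}T_{kpq},\qquad a_{jk}=\tfrac12e^f\nabla^g_i(e^{-f}T_{ijk}).$$
The form $e^{-f}a$ is coexact, hence coclosed. From $dT=0$ we get $T_{jpq}\nabla^g_jT_{kpq}=\frac16\nabla_k|T|^2$. With the contracted Bianchi identity of $g$, this gives
$$e^f\nabla^g_j(e^{-f}s_{jk})+\tfrac12T_{kij}a_{ij}=\nabla_kF,\qquad F=\tfrac12\mathrm{Scal}^g+\Delta f-\tfrac12|df|^2-\tfrac1{24}|T|^2.$$
Integrating by parts,
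$$\int|\nabla Z|^2e^{-f}=\int(s_{jk}+a_{jk})\big(\nabla^g_jZ_k-\tfrac12Z_iT_{ijk}\big)e^{-f}=-\int Z(F)\,e^{-f}=0.$$
So $Z$ is parallel, and $Z=0$ by irreducibility. Now (10) reads $\Delta e^{-f}=\frac16|T|^2e^{-f}$. Integration gives $T=0$. ∎

## 7. Complete examples with holonomy Sp(m)U(1)

Let $M=T^*\mathbb{CP}^m$, $m\ge2$, with Calabi's complete metric $g$ of holonomy $\mathrm{Sp}(m)$ [C]. Let $I$ be its complex structure and $\sigma$ its holomorphic symplectic form. Let $K$ generate a circle in $\mathrm{SU}(m+1)$, and let $L$ generate rotation of the fibres. These are commuting $I$-holomorphic Killing fields, independent on a dense open set. They satisfy $\mathcal L_K\sigma=0$ and $\mathcal L_L\sigma=i\sigma$.

We use the following theorem of Hitchin [H]. Let $TM\oplus T^*M=C_+\oplus C_-$ be an orthogonal splitting into a positive and a negative definite subbundle. Give $TM$ the metric of $C_+$ via $\rho$, and use the untwisted bracket. Then
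$$\nabla_{\rho(a)}\rho(a')=\rho\big([a,a']_{C_+}\big),\qquad a\in\Gamma(C_-),\ a'\in\Gamma(C_+),$$
is a metric connection with closed skew torsion. For $C_\pm=\{X\pm X^\flat\}$ it is $\nabla^g$.

Consider the orthogonal bundle map
$$\Psi_t(X+\xi)=X+t\big(\xi(K)L-\xi(L)K\big)+\xi.$$
It preserves the bracket of local sections invariant under $K$ and $L$. To see this, let $a=X+\xi$ and $a'=Y+\eta$ be invariant. Put $p=\xi(K)$, $q=\xi(L)$, $p'=\eta(K)$ and $q'=\eta(L)$. Then
$$[a,p'L-q'K]=(Xp')L-(Xq')K+p'dq-q'dp,$$
$$[pL-qK,a']=-(Yp)L+(Yq)K+q'dp-p'dq.$$
The term quadratic in $t$ vanishes. The covector part of $[a,a']$ takes the values $Xp'-Yp$ on $K$ and $Xq'-Yq$ on $L$. Thus $[\Psi_ta,\Psi_ta']=\Psi_t[a,a']$.

Apply Hitchin's theorem to $C_\pm=\Psi_t\{X\pm X^\flat\}$, and call the result $(g_t,\nabla^t)$. Define the skew endomorphism $\beta X=g(K,X)L-g(L,X)K$. Then $1+t\beta$ is an isometry $(TM,g)\to(TM,g_t)$. The connection $D^t=(1+t\beta)^{-1}\circ\nabla^t\circ(1+t\beta)$ has the same holonomy as $\nabla^t$, and
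$$D^t_{(1-t\beta)X}Y=\nabla^g_XY-t\,g(K,X)\mathcal L_LY+t\,g(L,X)\mathcal L_KY.\tag{11}$$
Indeed, (11) holds for invariant $X,Y$ by the bracket computation. The difference of its two sides is tensorial, and invariant local frames exist on a dense open set.

By (11), $D^t$ preserves $g$ and $I$, and $D^t\sigma=-it\,\alpha_t\otimes\sigma$ with $\alpha_t=K^\flat\circ(1-t\beta)^{-1}$. So its holonomy algebra lies in $\mathfrak{sp}(m)\oplus\mathfrak u(1)$. For small $t\ne0$ it projects onto both summands:

- The field $K$ is Killing and not parallel, so $d\alpha_0\neq0$. Hence $d\alpha_t\ne0$, and the line bundle $\mathbb C\sigma$ is not flat.
- At $t=0$, finitely many parallel translates of curvature endomorphisms span $\mathfrak{sp}(m)$. By continuity, their projections still do for small $t$.

Since $\mathfrak{sp}(m)$ is perfect, the holonomy algebra is all of $\mathfrak{sp}(m)\oplus\mathfrak u(1)$.

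It remains to prove completeness. Choose a smooth proper function $r\ge0$ with $|dr|_g$ bounded, and average it over the torus generated by $K$ and $L$. Then $dr\circ\beta=0$, so $|dr|_{g_t}=|dr\circ(1+t\beta)|_g=|dr|_g$. Hence $g_t$ is complete.

**Proof of Theorem A.** Riemannian groups occur on compact manifolds with $T=0$. Exotic groups are excluded by Corollary 7. The group $\mathrm{Sp}(m)\mathrm U(1)$ occurs on a complete manifold by this section, and on no compact manifold by §6. ∎

## 8. Proof of Theorem B

Let $\mathfrak h\subset\mathfrak{so}(V)$ be the Lie algebra of $H$. For $(v,\lambda)\in V\times\mathfrak h^*$, define a bilinear form on $\mathfrak h$ by
$$Q(x,y)=\langle xv,yv\rangle+\lambda([x,y]).$$
If $Q(x,\cdot)=0$, then $xv=0$ and $x$ stabilizes $\lambda$. Choose $\lambda$ regular, so that its stabilizer $\mathfrak t$ is abelian. Choose $v$ with a nonzero component in every isotypic summand of $V$ under $\mathfrak t$. Then $Q$ is nondegenerate at $(v,\lambda)$, and we work near this point.

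Define an $\mathfrak h$-valued 1-form $\omega_0$ by
$$Q(\omega_0,x)=d\lambda(x)-\langle xv,dv\rangle\qquad(x\in\mathfrak h).$$
Let $D_0$ be its covariant exterior derivative and $\Omega_0$ its curvature. Put $\theta=D_0v=dv+\omega_0v$. Since $(D_0\lambda)(x)=d\lambda(x)-\lambda([\omega_0,x])$, the definition says that
$$(D_0\lambda)(x)=\langle xv,\theta\rangle.\tag{12}$$
The pair $(\theta,\omega_0)$ is a coframe, since it determines $dv$ and $d\lambda$. So we can choose a small embedded $n$-ball $M$ on which $\theta$ is a coframe. We use $\theta$ to identify the tangent spaces of $M$ with $V$. This defines the metric.

Applying $D_0$ to (12), as an equation of $\mathfrak h^*$-valued forms, gives
$$Q(\Omega_0(u,u'),x)=-2\langle xu,u'\rangle.$$
Define $A:V\to\mathfrak h$ at each point by $Q(x,A_w)=-2\langle xv,w\rangle$. The torsion of $\omega_0$ is $D_0\theta=\Omega_0v$, and
$$\langle\Omega_0(u,u')v,w\rangle=-\tfrac12Q(\Omega_0(u,u'),A_w)=\langle A_wu,u'\rangle.\tag{13}$$

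Let $\nabla$ be the metric connection with connection form $\omega=\omega_0+A_\theta$. By (13), its torsion is
$$T(u,u',w)=\langle A_wu,u'\rangle+\langle A_uu'-A_{u'}u,w\rangle=b(A)(u,u',w),$$
which is a 3-form. By $D_0\Omega_0=0$, (12) and (13), we have $d(\lambda(\Omega_0))=b(A)$. So $T$ is closed.

Since $\omega$ is $\mathfrak h$-valued, the holonomy of $\nabla$ lies in $H$. To prove equality, let $D$ and $\Omega$ be the covariant exterior derivative and curvature of $\omega$. Put $\eta=Dv=\theta+A_\theta v$. From (12) and the definition of $A$,
$$(D\lambda)(x)=\langle xv,\theta\rangle+\lambda([x,A_\theta])=-\langle xv,\eta\rangle .$$
Applying $D$ gives
$$Q(x,\Omega(u,u'))=-2\langle x\,\eta(u),\eta(u')\rangle.\tag{14}$$

The map $\eta:V\to V$ is invertible. Indeed, suppose $w+A_wv=0$, and put $y=A_w$. For all $x$,
$$Q(x,y)=2\langle xv,yv\rangle=Q(x,y)+Q(y,x).$$
So $Q(y,\cdot)=0$, which gives $y=0$ and $w=0$.

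By (14), no nonzero $x\in\mathfrak h$ satisfies $Q(x,\Omega(u,u'))=0$ for all $u,u'$. Hence the curvature spans $\mathfrak h$ at every point, and the holonomy is exactly $H$.

Finally, suppose $H\subset\mathrm U(n/2)$. Then $\nabla$ preserves an orthogonal almost complex structure. Its Nijenhuis tensor is a multiple of the $(3,0)+(0,3)$ part of $T$ [N1, §2.3]. This part vanishes, because $T=b(A)\in\Lambda^1\wedge\Lambda^{1,1}$. So the structure is Hermitian, $\nabla$ is its Bismut connection, and $dT=0$ says that the metric is pluriclosed. ∎

## References

[AF] I. Agricola, Th. Friedrich, On the holonomy of connections with skew-symmetric torsion, *Math. Ann.* 328 (2004), 711–748.

[Be] M. Berger, Sur les groupes d'holonomie homogène des variétés à connexion affine et des variétés riemanniennes, *Bull. Soc. Math. France* 83 (1955), 279–330.

[C] E. Calabi, Métriques kählériennes et fibrés holomorphes, *Ann. Sci. École Norm. Sup.* 12 (1979), 269–294.

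[CS] R. Cleyton, A. Swann, Einstein metrics via intrinsic or parallel torsion, *Math. Z.* 247 (2004), 513–528.

[D] E. B. Dynkin, Semisimple subalgebras of semisimple Lie algebras, *Amer. Math. Soc. Transl.* (2) 6 (1957), 111–244.

[DHPT] S. Demulder, F. Hassler, G. Piccinini, D. Thompson, Generalised cosets, arXiv:1912.11036.

[dlOQ] X. de la Ossa, F. Quevedo, Duality symmetries from non-abelian isometries in string theory, *Nucl. Phys. B* 403 (1993), 377–394.

[G] A. Galaev, One component of the curvature tensor of a Lorentzian manifold, *J. Geom. Phys.* 60 (2010); arXiv:1001.4441.

[H] N. Hitchin, Brackets, forms and invariant functionals, *Asian J. Math.* 10 (2006), 541–560.

[HO] J. Hano, H. Ozeki, On the holonomy groups of linear connections, *Nagoya Math. J.* 10 (1956), 97–100.

[HP] P. Howe, G. Papadopoulos, Holonomy groups and W-symmetries, *Comm. Math. Phys.* 151 (1993).

[HT] G. Horowitz, A. Tseytlin, A new class of exact solutions in string theory, arXiv:hep-th/9409021.

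[IP] S. Ivanov, A. Petkov, The Riemannian curvature identities for the torsion connection on Spin(7)-manifold and generalized Ricci solitons, arXiv:2307.06438.

[IS] S. Ivanov, N. Stanchev, The Riemannian curvature identities of a $G_2$ connection with skew-symmetric torsion and generalized Ricci solitons, arXiv:2307.05619.

[J] D. Joyce, *Compact Manifolds with Special Holonomy*, Oxford University Press, 2000.

[KS] C. Klimčík, P. Ševera, Dressing cosets, *Phys. Lett. B* 381 (1996), 56–61.

[L] T. Leistner, On the classification of Lorentzian holonomy groups, *J. Differential Geom.* 76 (2007), 423–484.

[LM] O. Lunin, J. Maldacena, Deforming field theories with U(1)×U(1) global symmetry and their gravity duals, *JHEP* 05 (2005), 033.

[LRT] E. Lauret, F. Rossi Bertone, A. Tolcachier, First Laplace eigenvalue of strongly isotropy irreducible spaces, arXiv:2511.14463.

[MS1] A. Moroianu, P. Schwahn, Submersion constructions for geometries with parallel skew torsion, arXiv:2409.14421.

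[MS2] A. Moroianu, P. Schwahn, Geometries with parallel, skew-symmetric and closed torsion, arXiv:2605.13227.

[N1] P.-A. Nagy, Connexions with totally skew-symmetric torsion and nearly-Kähler geometry, arXiv preprint, September 2007.

[N2] P.-A. Nagy, Skew-symmetric prolongations of Lie algebras and applications, *J. Lie Theory* 23 (2013), 1–33.

[Ni] L. Ni, Hermitian connections and holonomy with parallel torsions, arXiv:2611.28243.

[OR] C. Olmos, S. Reggiani, The skew-torsion holonomy theorem and naturally reductive spaces, *J. Reine Angew. Math.* 664 (2012), 29–53.

[P] G. Papadopoulos, On the rigidity of special and exceptional geometries with torsion a closed 3-form, arXiv:2511.20568.

[R] S. Reggiani, A Berger-type theorem for metric connections with skew-symmetric torsion, arXiv:1111.5044.

[Si] J. Simons, On the transitivity of holonomy systems, *Ann. of Math.* 76 (1962), 213–234.

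[St] L. Stecker, Reducible holonomy in closed torsion geometries, arXiv:2602.01458.

[W] J. A. Wolf, The geometry and structure of isotropy irreducible homogeneous spaces, *Acta Math.* 120 (1968), 59–148; correction, 152 (1984), 141–142.
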